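\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\def\reals{{\mathbb R}}
\def\integers{{\mathbb Z}}
\def\rationals{{\mathbb Q}}
\def\ball{{\mathbb B}}
\def\eps{\varepsilon}
\def\ov{\overline}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\cY{{\mathcal Y}}
\def\fY{{\mathfrak Y}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Power decay for multilinear oscillatory integrals]
{Power decay for multilinear oscillatory integrals \\ via antisymmetrization}
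\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

To surjective linear maps $\ell_j:\reals^d\to\reals^{d_j}$, $1\le j\le n$, a real polynomial $P$, and a cutoff $\eta\in C^1_0(\reals^d)$ are associated the forms
\begin{equation}\label{form}
\cI_\lambda(f_1,\dots,f_n)=\int_{\reals^d}e^{i\lambda P(y)}\prod_{j=1}^n f_j(\ell_j(y))\,\eta(y)\,dy .
\end{equation}
For which data are there $\delta>0$ and $C<\infty$ such that
\begin{equation}\label{decay}
|\cI_\lambda(f_1,\dots,f_n)|\le C|\lambda|^{-\delta}\prod_j\norm{f_j}_{L^\infty}
\quad\text{for all $\lambda\ne0$ and all $f_j$?}
\end{equation}
No decay is possible if $P=\sum_j p_j\circ\ell_j$ for some polynomials $p_j$. Such a phase is called \emph{degenerate}.

Christ, Li, Tao, and Thiele \cite{CLTT} raised the problem of characterizing \eqref{decay}, and asked whether nondegeneracy suffices. They showed that it does when every $d_j=d-1$, and when every $d_j=1$, $n<2d$, and the maps are in general position. Christ \cite{reduction} treated maps in general position with $2\max_jd_j+\sum_jd_j\le2d$. Christ and Oliveira e Silva \cite{COS} treated three maps $\reals^{2\kappa}\to\reals^\kappa$ with pairwise transverse nullspaces. Further cases are in \cite{DMV,greenblatt}.

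For arbitrary maps with rational matrices, Christ \cite{christ} proved that nondegeneracy can always be detected on a finite set, called a witness. He deduced from the Furstenberg--Katznelson theorem that the associated sublevel sets are uniformly small. Whether the integrals \eqref{form} decay at any rate at all was left open there.

In this paper we prove that \eqref{decay} holds for all cutoffs if and only if $P$ has a finite witness. Nothing is assumed about the number of maps, their ranks, or their relative position. In particular, the question of Christ, Li, Tao, and Thiele has an affirmative answer whenever the maps have rational, or more generally algebraic, entries.

The principal difficulty appears when the nullspaces of two maps fail to span $\reals^d$, as they must if $d_i+d_j>d$. An arbitrary bounded factor can then be passed from $f_i$ to $f_j$. Consequently no Gowers uniformity norm of an individual function controls $\cI_\lambda$, and the route through inverse theorems suggested in \cite{christ} is not directly available.

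We use no inverse theorem. A witness allows us to lift the problem to a torus on which a finite group $W$ acts. Antisymmetrization over $W$ amplifies the phase and cancels every $f_j$. The Cauchy--Schwarz inequality produces the antisymmetrized expression only with an independent translation in each factor, and these translations destroy the cancellation. Most of the paper is devoted to repairing this defect, one layer of structure at a time.

Several ingredients have precedents. Replacing a factor by a dual function is a device found in \cite{CLTT,PP,manners}. The use of one Cauchy--Schwarz configuration in several different modes is inspired by the gates of Manners \cite{manners}, who obtained polynomial bounds in the true complexity problem for scalar linear forms. Box norms are due to Gowers and to Host; see \cite{gowers,host}. Our induction is modeled on the use of maximal factors and compact extensions in \cite{FK}. Lemma~\ref{lemma:base} plays the part of the commutativity of the structure groups in \cite{HK}.

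\section{Results}

\begin{definition}[\cite{christ}]
A polynomial $P$ has a \emph{finite witness} if there is a finite set $S\subset\reals^d$ on which $P$ does not agree with any sum $\sum_jg_j\circ\ell_j$, the $g_j$ being arbitrary functions.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\ell_1,\dots,\ell_n$ be surjective linear maps and let $P$ be a real polynomial. Then \eqref{decay} holds for every $\eta\in C^1_0(\reals^d)$ if and only if $P$ has a finite witness.
\end{theorem}

The substance of the theorem is the sufficiency. Necessity follows from an elementary variant of the construction in \cite[Remark 2.1]{christ}.

Call $\{\ell_j\}$ \emph{algebraic} if there are bases of $\reals^d$ and of the $\reals^{d_j}$ in which all the matrices have algebraic entries. This includes the rationally commensurate families of \cite{christ}. Let $\norm{\cdot}_{\rm ND}$ be a norm on the space of real polynomials of degree at most $D$ modulo degenerate ones. The next result is the uniform power decay property of \cite{CLTT,reduction}.

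\begin{theorem}\label{thm:algebraic}
Let $\{\ell_j\}$ be algebraic and let $D\ge1$. There is $\delta>0$ such that for each $\eta\in C^1_0(\reals^d)$, all real polynomials $P$ of degree at most $D$, and all $f_j$,
\[
\Big|\int e^{iP}\prod_j(f_j\circ\ell_j)\,\eta\Big|\le C_\eta(1+\norm{P}_{\rm ND})^{-\delta}\prod_j\norm{f_j}_{L^\infty}.
\]
In particular, every nondegenerate polynomial satisfies \eqref{decay}.
\end{theorem}

Both theorems rest on a multilinear form of van der Corput's lemma. Let $I$ be the disjoint union of two sets $I^+,I^-$ of cardinality $m$, and put $\eps_\alpha=\pm1$ for $\alpha\in I^\pm$.

\begin{definition}
A family $(a_\alpha)_{\alpha\in I}$ of vectors in $\reals^d$ is \emph{balanced} if for each $j$, the list $(\ell_j(a_\alpha))_{\alpha\in I^-}$ is a rearrangement of the list $(\ell_j(a_\alpha))_{\alpha\in I^+}$.
\end{definition}

\begin{theorem}\label{thm:vdc}
Let $(a_\alpha)$ be balanced, let $D\ge1$, and put $L_D=\sum_\alpha\eps_\alpha(a_\alpha\cdot\nabla)^D$. Let $P$ be a real $C^{D+1}$ function on a neighborhood $U$ of the support of $\eta$, and suppose that $L_DP$ does not vanish on that support. Then \eqref{decay} holds, with $\delta$ depending only on $m$ and $D$. The constant $C$ depends on $P$ only through $\norm{P}_{C^{D+1}(U)}$ and a lower bound for $|L_DP|$ on the support.
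\end{theorem}

We record two further consequences. They strengthen Theorems 2.3--2.5 of \cite{christ}.

\begin{theorem}\label{thm:smooth}
Let $P$ be a real $C^\infty$ function. Suppose that at each point of the support of $\eta$, some Taylor polynomial of $P$ has a finite witness. Then \eqref{decay} holds. If $\{\ell_j\}$ is algebraic, it suffices that these Taylor polynomials be nondegenerate.
\end{theorem}

\begin{corollary}\label{cor:equi}
Suppose that $\eta\ge0$, $\int\eta=1$, and \eqref{decay} holds. Put $d\mu=\eta\,dy$. Then for all real measurable $g_j$, all $\lambda\neq0$ and $\eps>0$, and all arcs $J\subset\reals/2\pi\integers$,
\begin{gather}
\Big|\mu\Big\{\lambda P-\sum_jg_j\circ\ell_j\in J\Big\}-\frac{|J|}{2\pi}\Big|\le C|\lambda|^{-\delta},\label{equi}\\
\mu\Big\{\Big|P-\sum_jg_j\circ\ell_j\Big|<\eps\Big\}\le C\eps^{\delta/(1+\delta)}.\label{sublevel}
\end{gather}
\end{corollary}

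Indeed, \eqref{equi} follows from the Erd\H{o}s--Tur\'an inequality, because the $k$-th Fourier coefficient of the relevant distribution is $O(|k\lambda|^{-\delta})$. Taking $\lambda=\eps^{-1/(1+\delta)}$ gives \eqref{sublevel}.

Finally we state the model inequality to which everything will be reduced. Let $X=(\reals/\integers)^I$. Let $W$ be the group of permutations of $I$ which either preserve $I^+$ and $I^-$, or interchange them. Call the former \emph{positive} and the latter \emph{negative}, and put $\eps(w)=\pm1$ accordingly. The group $W$ acts on $X$ by permuting coordinates. To each negative involution $r\in W$ associate the subtorus
\[
K_r=\{x\in X: rx=-x\}=(1-r)X .
\]
Put $\cL=\sum_\alpha\eps_\alpha\partial_\alpha^D$. Let $\Psi_\lambda$ be the set of periodizations of functions $\zeta e^{iQ}$ on $\reals^I$ of the following kind. The function $\zeta$ is supported in a cube of side $1/4$ parallel to the axes, $\norm{\zeta}_{C^{2m}}\le1$, and $Q$ is a real polynomial of degree at most $D$ with $\cL Q\ge\lambda$.

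\begin{proposition}\label{prop:torus}
There are $C,\delta>0$, depending only on $m$ and $D$, such that
\[
\Big|\int_X\psi\prod_rf_r\Big|\le C\lambda^{-\delta}
\]
whenever $\lambda\ge1$, $\psi\in\Psi_\lambda$, and for each negative involution $r$, the function $f_r$ is continuous, invariant under translation by $K_r$, and bounded by $1$.
\end{proposition}

\section{Proofs of Theorems \ref{thm:vdc} and \ref{thm:main}}\label{section:reduction}

In this section we assume Proposition~\ref{prop:torus}.

\begin{proof}[Proof of Theorem~\ref{thm:vdc}]
We may suppose that $|\lambda|$ is large and that $|f_j|\le1$. By bounded convergence we may also suppose that the $f_j$ are continuous. Put $\Theta x=\sum_\alpha x_\alpha a_\alpha$ for $x\in\reals^I$. Since the family is balanced, for each $j$ there is a negative involution $r_j$ with
\begin{equation}\label{factor}
\ell_j(\Theta x)=\sum_{\alpha\in I^+}(x_\alpha+x_{r_j\alpha})\,\ell_j(a_\alpha).
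\end{equation}

Fix $\zeta$ supported in $[0,1/4]^I$ with $\norm{\zeta}_{C^{2m}}\le1$ and $\int\zeta>0$. Put $\rho=|\lambda|^{-2/(2D+1)}$. In \eqref{form}, substitute $y+\rho\Theta x$ for $y$ and average against $\zeta(x)\,dx$. Replace $\eta(y+\rho\Theta x)$ by $\eta(y)$, and replace $\lambda P(y+\rho\Theta x)$ by its Taylor polynomial $Q_y(x)$ of degree $D$ in $x$. The total error is $O(\rho+|\lambda|\rho^{D+1})=O(\rho^{1/2})$. It therefore suffices to bound
\begin{equation}\label{local}
\int e^{iQ_y(x)}\prod_jf_j\big(\ell_j(y)+\rho\ell_j(\Theta x)\big)\,\zeta(x)\,dx
\end{equation}
for $y$ in the support of $\eta$.

The constant $\cL Q_y=\lambda\rho^DL_DP(y)$ has modulus at least $c\rho^{-1/2}$. After a complex conjugation we may take it to be positive. By \eqref{factor}, the $j$-th factor in \eqref{local} agrees on $[0,1/4]^I$ with a continuous $K_{r_j}$-invariant function on $X$ bounded by $1$. Proposition~\ref{prop:torus} bounds \eqref{local} by $C\rho^{\delta/2}$.
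\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:main}]
Let $S$ be a witness. The linear functionals on $\reals^S$ which annihilate all functions $g_j\circ\ell_j$ form the nullspace of an integer matrix. Hence one with integer coefficients $c_s$ fails to annihilate $P$. List each $s\in S$ exactly $|c_s|$ times, in $I^+$ or in $I^-$ according to the sign of $c_s$. This gives a balanced family with $\sum_\alpha\eps_\alpha P(a_\alpha)\ne0$.

For any $y\in\reals^d$, the family $(a_\alpha-y)$ is also balanced. If $L_D$ is formed from it, then by Taylor's formula
\begin{equation}\label{taylor}
0\ne\sum_\alpha\eps_\alpha P(a_\alpha)=\sum_{D=1}^{\deg P}\frac{L_DP(y)}{D!}.
\end{equation}
Thus Theorem~\ref{thm:vdc} applies in a neighborhood of each point, and a partition of unity gives \eqref{decay}.
\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{thm:main}]
Suppose that $P$ has no finite witness, and let $\tau>0$. Let $\Gamma_k\subset\reals$ be the additive group generated by all products of at most $k$ entries of the matrices $\ell_j$, the empty product included. Its rank $\varrho_k$ grows at most polynomially in $k$, so $\varrho_{k+1}\le(1+\tau)\varrho_k$ for some $k$.

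Take large boxes relative to bases of $\Gamma_k$ and $\Gamma_{k+1}$, and rescale them. This gives finite sets $A,B\subset\reals$ with the following properties. The set $A^d$ lies in the unit ball, $2\le|B|\le|A|^{1+2\tau}$, and $B$ contains all coordinates of $a-a'$ and of $\ell_j(a-a')$ for $a,a'\in A^d$.

Let $\nu$ be large and let $t$ be a random point of $[0,1/\nu]^\nu$. For each nonzero $b\in B^\nu$, the probability that $|t\cdot b|<\rho$ is at most $C\nu\rho$. Hence if $\rho=c\nu^{-1}|B|^{-\nu}$ with $c$ small, there is a $t$ for which none of these events occurs. Put
\[
S=\{t_1a_1+\dots+t_\nu a_\nu: a_1,\dots,a_\nu\in A^d\}.
\]
Then $S$ consists of $|A|^{d\nu}$ points of the unit ball. Both $S$ and the sets $\ell_j(S)$ are $\rho$-separated.

By hypothesis $P=\sum_jg_j\circ\ell_j$ on $S$. Extend $g_j$ so that it is constant on the ball of radius $\rho/3$ about each point of $\ell_j(S)$. Then $|P-\sum_jg_j\circ\ell_j|<C\rho$ on a $c\rho$-neighborhood of $S$. That neighborhood has measure at least
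\[
c(|A|^\nu\rho)^d\ge c\nu^{-d}|B|^{-2\tau d\nu}.
\]
Let $\eta\geq0$ be bounded below on the ball of radius $2$. If \eqref{decay} held, we could choose $2\tau d<\delta/(1+\delta)$ and contradict \eqref{sublevel} as $\nu\to\infty$.
\end{proof}

\section{Proof of Proposition~\ref{prop:torus}}

Integrals over cosets of closed subgroups are taken with respect to the invariant probability measure. Recall that every subtorus of a torus is a direct summand. We write $\ball$ for the unit ball of $C(X)$ and $\cC$ for complex conjugation, and we put
\[
\ip fg=\int_Xf\ov g,\qquad\Delta_hf(x)=f(x)\ov{f(x+h)}.
\]
Only the following properties of the phase will be used.

\begin{lemma}\label{lemma:phase}
Let $\psi\in\Psi_\lambda$.
\begin{enumerate}
\item[(a)] $|\int\psi|\le C\lambda^{-1/D}$.
\item[(b)] For any $h_w\in X$, the function
\[
\prod_{\eps(w)=1}\psi(wx+h_w)\prod_{\eps(w)=-1}\ov{\psi(wx+h_w)}
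\]
belongs to $C\Psi_\lambda$.
\item[(c)] $\norm{\Delta_{h_1}\cdots\Delta_{h_D}\psi}_{C^{2m}}\le C$ for all $h_1,\dots,h_D\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a unit vector $\xi$ for which the constant $(\xi\cdot\nabla)^DQ$ has modulus at least $c\lambda$. Thus (a) is van der Corput's lemma \cite[Chapter VIII]{stein} on lines parallel to $\xi$.

A cube of side $1/4$ meets at most one integer translate of another. So in a product of such functions the amplitudes multiply and the polynomial phases add. Now (b) follows from $\cL(Q\circ w)=\eps(w)\cL Q$, and (c) holds because each difference lowers the degree of the phase.
\end{proof}

\medskip\noindent{\bf Negligible algebras.}\
A \emph{family} is a subset $\cF$ of $\ball$. We put
\[
\norm g_\cF=\sup_{f\in\cF}|\ip gf|.
\]
A family is \emph{negligible} if there are $C,c>0$ such that $\norm\psi_\cF\le C\lambda^{-c}$ for all $\lambda\ge1$ and $\psi\in\Psi_\lambda$. The \emph{transforms} of $f$ are the functions $f(wx+h)$, with $w\in W$ and $h\in X$, and their conjugates.

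An \emph{algebra} is a collection of families which contains the family of constants in $\ball$ and is closed under the following operations: taking subsets, finite unions, closed convex hulls, sets of products $\cF\cF'$, and sets of all transforms. An algebra is \emph{negligible} if each of its families is.

Call a subtorus \emph{admissible} if it contains some $K_r$. This notion is $W$-invariant. Let $\cB(H)$ be the family of $H$-invariant functions in $\ball$. We prove the following by induction on $q$.
\begin{quote}
$(S_q)$ The algebra generated by the families $\cB(H)$, with $H$ admissible of codimension at most $q$, is negligible.
\end{quote}
The statement $(S_0)$ is Lemma~\ref{lemma:phase}(a), and $(S_m)$ implies Proposition~\ref{prop:torus}.

Fix $q\ge1$ and assume $(S_{q-1})$. By Zorn's lemma, the algebra in $(S_{q-1})$ is contained in a maximal negligible algebra $\fY$, which is fixed from now on. Families in $\fY$ are called \emph{harmless}. Admissible subtori of codimension less than $q$ are called \emph{large}. Thus $\cB(K)$ is harmless when $K$ is large.

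When we say that a function occurring in a proof is harmless, we mean that all the functions which can so occur form a harmless family. That family, like the constants $C,c$, may depend on subtori, endomorphisms, numbers of factors, and families already fixed. It may not depend on individual functions, on translations, or on $\lambda$. The letters $\cY,\cY'$ denote harmless families, which may change from line to line.

By maximality, a family $\cF$ is harmless provided that for each $k$ and each harmless $\cY$, the products $bf_1\cdots f_k$ form a negligible family. Here $b\in\cY$, and the $f_i$ are transforms of members of $\cF$.

\begin{lemma}\label{lemma:max}
{\rm(a)} If $\norm g_\cF\le C\norm g_\cY^c$ for all $g\in\ball$ and some harmless $\cY$, then $\cF$ is harmless.

{\rm(b)} The unit ball of $C^{2m}(X)$ is harmless.
\end{lemma}

\begin{proof}
In (a), the hypothesis persists for transforms. In $\ip\psi{bf_1\cdots f_k}$ we can therefore replace the $f_i$ by harmless functions, one at a time, with polynomial loss. In (b), $\psi\ov{f_1\cdots f_k}\in C\Psi_\lambda$.
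\end{proof}

\medskip\noindent{\bf Wires and switches.}\
Let $L$ be a subtorus. An \emph{$L$-wire} is an operator
\[
Ef(x)=\int_{x+L}E(x,x')f(x')\,dx'
\]
with continuous kernel, such that the functions $x\mapsto E(x,x+\kappa)$, $\kappa\in L$, are harmless. As above, this is a property of a set of operators.

Wires are contractions on $L^\infty$ and on $L^2$, and they map harmless families to harmless families. The adjoint of an $L$-wire is an $L$-wire. The product of an $L$-wire and an $L'$-wire is an $(L+L')$-wire: its kernel is obtained by averaging over the fibers of the addition map $L\times L'\to L+L'$.

The following terminology will shorten several verifications. Consider an integral depending on $x\in X$. Suppose that a variable $p$ is written as $\gamma x+p'$, where $\gamma$ is an endomorphism, and $p'$ is either a constant or a new variable of integration whose range does not depend on $x$. We then say that $p$ has \emph{label} $\gamma$.

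The integral is harmless if labels can be assigned so that each factor of the integrand is a harmless function of $x$. Two kinds of factor are always harmless:
\begin{enumerate}
\item[(H1)] the kernel of a wire, if both arguments have the same label $w\in W$;
\item[(H2)] any continuous function bounded by $1$, if the labels of all its arguments vanish on one large subtorus.
\end{enumerate}

For a large subtorus $K$ put
\[
W_K=\{w\in W:(w-1)X\subset K\}.
\]
This is a group which preserves $K$, and it contains $r$ whenever $K\supset K_r$. A \emph{pair} $(K,G)$ consists of a large subtorus $K$ and a subgroup $G\subset W_K$ containing a negative element. An \emph{idle map} for $K$ is an endomorphism $\pi$ of $X$ with $\pi K=0$ and $(1-\pi)X\subset K$.

Put $N=2|W|\ge4$. A \emph{word} for $(K,G)$ is a sequence $(\gamma_i)_{i\in\integers/N\integers}$ of one of two types.
\begin{itemize}
\item In a \emph{short word}, $\gamma_0=1$ and $\gamma_i=1$ for one odd $i$.
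\item In a \emph{full word}, each $w\in G$ occurs exactly once, at a position $i$ with $(-1)^i=\eps(w)$.
\end{itemize}
In both cases all remaining entries are equal to a single idle map for $K$.

Let $X_K^N$ be the group of $N$-tuples of points lying in a common coset of $K$. Let $Y,Z,Z'$ be tori, and let $M(x,y,z,z')$ be a continuous function on $X\times Y\times Z\times Z'$ bounded by $1$. Its \emph{ring} is the function on $X_K^N$ given by
\[
\Lambda_M(x_0,\dots,x_{N-1})=\int\prod_{i\text{ even}}M(x_i,y,z_i,z_{i+1})\,\ov{M(x_{i+1},y,z_{i+2},z_{i+1})}\;dy\,dz .
\]
Here indices are taken modulo $N$, and $z_i$ ranges over $Z$ for even $i$ and over $Z'$ for odd $i$. An \emph{output} of $M$ is a function
\[
u(x)=\int M(x,y,z,z')\,\phi(x,y,z)\,\phi'(x,y,z')\,dy\,dz\,dz',
\]
where $\phi,\phi'$ are continuous, bounded by $1$, and $K$-invariant in $x$.

\begin{definition}
A set of such functions $M$, called \emph{switches}, is a \emph{$(K,G)$-class} if for every word $(\gamma_i)$ for $(K,G)$, the functions
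\[
x\mapsto\Lambda_M(\gamma_0x+h_0,\dots,\gamma_{N-1}x+h_{N-1}),
\]
with $M$ in the set and $h\in X_K^N$, form a harmless family. The outputs of all switches in a $(K,G)$-class form a \emph{family of $(K,G)$-outputs}.
\end{definition}

Multiplying two switches, with independent auxiliary variables, multiplies their rings and their outputs. So products of boundedly many $(K,G)$-outputs are again $(K,G)$-outputs. The same is true of conjugates and of the constant $1$. Replacing $x$ by $wx+h$ turns $(K,G)$-outputs into $(w^{-1}K,w^{-1}Gw)$-outputs, since conjugation by $w$ carries words to words. Note also that $w^{-1}W_Kw=W_{w^{-1}K}$.

\begin{lemma}\label{lemma:ring}
Let $M$ belong to a $(K,G)$-class, let $u$ be an output of $M$, and let $g\in\ball$. Then
\begin{equation}\label{ring}
\int_{X_K^N}\ov{\Lambda_M(x_0,\dots,x_{N-1})}\prod_i\cC^ig(x_i)\ \ge\ |\ip gu|^N .
\end{equation}
Moreover there is a $K$-wire $E$ such that $\ip g{Eg}\ge|\ip gu|^N$, and $Eg$ lies in the closed convex hull of the outputs of $M$.
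\end{lemma}

\begin{proof}
Fix $y$ and a coset of $K$. Let $T$ be the operator whose kernel $T(z,z')$ is the integral of $g(x)\ov{M(x,y,z,z')}$ over that coset. The left side of \eqref{ring} is the average of $\operatorname{trace}(TT^*)^{N/2}\ge\norm T^N$. On the other hand, $|\ip gu|$ is at most the average of $\norm T$. H\"older's inequality gives \eqref{ring}.

Define
\[
E(x_0,x_1)=\int\Lambda_M(x_0,\dots,x_{N-1})\prod_{i\ge2}\cC^{i+1}g(x_i)\,dx_2\cdots dx_{N-1}.
\]
Then $\ip g{Eg}$ is the left side of \eqref{ring}. Give $x_0,x_1$ the label $1$, and give the other variables an idle label. This is a short word, so with (H2) it shows that $E$ is a $K$-wire.

Finally, expand $\Lambda_M$ in the formula for $Eg(x_0)$, and fix $z_2$. Apart from $M(x_0,y,z_0,z_1)$, the integrand then splits into a part involving $z_1$ and a part involving $z_0$. After integration in the remaining variables, each part depends on $x_0$ only through its coset. Thus $Eg$ is an average over $z_2$ of outputs of $M$.
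\end{proof}

In particular, for each family $\cO$ of $(K,G)$-outputs there is a harmless $\cY$ with
\begin{equation}\label{difference}
\norm g_\cO^N\le\int_K\norm{\Delta_\kappa g}_\cY\,d\kappa\qquad\text{for all }g\in\ball .
\end{equation}

The next lemma enlarges both members of a pair. The idea is to provide a separate ring for each coset of $G$, and to steer each entry of a word into the appropriate ring.

\begin{lemma}\label{lemma:extend}
Let $\cO$ be a family of $(K,G)$-outputs, let $L$ be a subtorus, and put $K'=K+L$. Given a set of $L$-wires $B$, there is a family $\cO'$ of $(K',W_{K'})$-outputs such that
\[
|\ip g{Bu}|\le C\norm g_{\cO'}^c\qquad\text{for all $B$, all $u\in\cO$, and all $g\in\ball$.}
\]
\end{lemma}

\begin{proof}
Let $u$ be an output of $M$, and put $\theta=|\ip g{Bu}|$. Let $\mathcal V$ be the closed convex hull of the outputs of $M$.

\smallskip
\emph{Step 1: preparation.}
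Apply Lemma~\ref{lemma:ring} to $B^*g$. We obtain a $K$-wire $E_1$ such that $v_1=E_1B^*g\in\mathcal V$ and $\norm{v_1}_2\ge\theta^N$. Put $E=BE_1^*$, which is a $K'$-wire. Then $v_1=E^*g$, so $\norm{Ev_1}_2\ge\norm{v_1}_2^2$. Hence $\ip{E^*Ev_1}{v_1}\ge\theta^{4N}$.

Apply Lemma~\ref{lemma:ring} again, this time to $E^*Ev_1$. We obtain a $K$-wire $E_2$ such that $v_2=E_2E^*Ev_1\in\mathcal V$ and $\ip{E^*Ev_1}{v_2}\ge c\theta^C$. Put $g'=E^*Ev_2$. Then
\[
|\ip{g'}{v_1}|\ge c\theta^C,\qquad\text{and}\qquad g'=Fg\ \text{ for a $K'$-wire }F .
\]

\smallskip
\emph{Step 2: the new switch.}
Index the cosets $Gw_t$ of $G$ in $W_{K'}$ by a set $T$ of odd positions. Choose the representatives $w_t$ to be positive, with $w_t=1$ for the coset $G$ itself.

Apply \eqref{ring} to $g'$. Substitute $g'=Fg$ at position $0$, and $g'=E^*Ev_2$ at the positions $t\in T$. By multilinearity there are outputs $u_t$ of $M$ such that $|\ip g{u'}|\ge c\theta^C$, where
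\[
u'(x)=\int_{(x+K')^T}A(x,s)\prod_{t\in T}u_t(s_t)\,ds
\]
and
\[
A(x,s)=\int F^*(x,p_0)\,\Lambda_M(p)\prod_{t\in T}E^*(p_t,n_t)E(n_t,s_t)\prod_{i\notin T\cup\{0\}}\cC^{i+1}g'(p_i)\;dp\,dn .
\]
In the last integral $p\in X_K^N$, and all the $p_i$ and $n_t$ lie in $x+K'$.

Fix an idle map $\pi_0$ for $K'$. Write $s_t=\pi_0x+\tilde y_t+\kappa_t$ with $\tilde y_t\in K'$ and $\kappa_t\in K$. Define
\[
M'\big(x,(y_t,\tilde y_t)_t,(z_t)_t,(z'_t)_t\big)=\int_{K^T}A(x,s)\prod_{t\in T}M(s_t,y_t,z_t,z'_t)\,d\kappa .
\]
The functions $\phi,\phi'$ which define $u_t$ do not depend on $\kappa_t$. Therefore $u'$ is an output of $M'$, relative to $K'$. The ring of $M'$ is
\begin{equation}\label{newring}
\Lambda_{M'}(x_0,\dots,x_{N-1})=\int\prod_i\cC^iA\big(x_i,(s_{t,i})_t\big)\prod_{t\in T}\Lambda_M\big((s_{t,i})_i\big)\,ds .
\end{equation}
Here, independently for each $t$, $(s_{t,i})_i$ ranges over those tuples in $X_K^N$ which lie in $x_0+K'$.

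\smallskip
\emph{Step 3: the $M'$ form a $(K',W_{K'})$-class.}
Let $(\gamma_i)$ be a word for $(K',W_{K'})$, with idle map $\pi'$. Fix an idle map $\pi$ for $K$. In \eqref{newring}, $x_i$ has label $\gamma_i$. Give $s_{t,i}$ the label
\[
\gamma_{t,i}=\gamma_i\ \text{ if }\gamma_i\in Gw_t,\qquad\gamma_{t,i}=\pi w_t\ \text{ otherwise.}
\]
This respects the constraints on $s$, because $\gamma_{t,i}x\equiv w_tx$ modulo $K$ and $w_tx\equiv x$ modulo $K'$. For each $t$, the sequence $(\gamma_{t,i}w_t^{-1})_i$ is either a word for $(K,G)$ or is identically $\pi$. So the factors $\Lambda_M$ in \eqref{newring} are harmless.

It remains to treat the factors $A$. Note that $\pi'$ vanishes on $w^{-1}K\subset K'$ for every $w\in W_{K'}$.

Suppose first that the first argument of $A$ has label $\pi'$. Then each $s_t$ has label $\pi w_t$. Give all the $p_i$ and $n_t$ the label $\pi'$. The labels in $E(n_t,s_t)$ vanish on $w_t^{-1}K$, and those in every other factor vanish on $K'$. So (H2) applies to all factors.

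Suppose next that the first argument has label $w\in Gw_t$. Then $s_t$ has label $w$, while $s_{t'}$ has label $\pi w_{t'}$ for $t'\ne t$. Give $p_0,p_t,n_t$ the label $w$. Give the other $p_i$ the label $\pi w$, and the other $n_{t'}$ the label $\pi'$. The factors are harmless for the following reasons.
\begin{itemize}
\item The factor $\Lambda_M(p)$ carries a short word, composed with $w$.
\item The factors $F^*(x,p_0)$, $E^*(p_t,n_t)$, and $E(n_t,s_t)$ fall under (H1).
\item For $t'\ne t$, the labels in $E(n_{t'},s_{t'})$ vanish on $w_{t'}^{-1}K$.
\item In all remaining factors, the labels vanish on $w^{-1}K$.\qedhere
\end{itemize}
\end{proof}

\medskip\noindent{\bf Outputs are harmless.}\
The group $W$ and the phase now interact.

\begin{lemma}\label{lemma:outputs}
For every pair $(K,G)$, every family of $(K,G)$-outputs is harmless.
\end{lemma}

\begin{proof}
We use downward induction on the dimension of $K$. For a given $K$ it suffices to treat $G=W_K$. Indeed, the general case then follows from Lemma~\ref{lemma:max}(a) and Lemma~\ref{lemma:extend}, with $L=\{0\}$ and $B$ the identity.

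\smallskip
\emph{Case 1: $K=X$.}
Here $G=W$ and the idle map is $0$. A product of transforms of outputs is a single output $u$. So we must bound $\theta=|\ip\psi{bu}|$, where $b$ is harmless.

Apply \eqref{ring} to $g=\psi\ov b$. Substitute $x_i=\gamma_ix+h_i$, where $(\gamma_i)$ is a full word, and average over $h\in X^N$. For some $h$,
\[
\theta^N\le\Big|\int_X\ov{\Lambda_M\big((\gamma_ix+h_i)_i\big)}\prod_i\cC^ig(\gamma_ix+h_i)\,dx\Big| .
\]
The factors at idle positions are constant. By Lemma~\ref{lemma:phase}(b), the other factors $\psi$ multiply to an element of $C\Psi_\lambda$. Everything else is harmless. Therefore $\theta\le C\lambda^{-c}$.

\smallskip
\emph{Case 2: $K\ne X$.}
Let $K_1,\dots,K_\nu$ be the distinct subtori $wK$. A product of transforms of outputs has the form $u_1\cdots u_\nu$, where $u_l$ is a $(K_l,W_{K_l})$-output. Put
\[
\theta=|\ip\psi{bu_1\cdots u_\nu}|,
\]
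with $b$ harmless. We show that $u_1$ can be replaced by a harmless function in such a way that the inner product remains at least $c\theta^C$. Doing the same for $u_2,\dots,u_\nu$ in turn gives $\theta\le C\lambda^{-c}$, as required.

Put $g=\psi\,\ov{bu_2\cdots u_\nu}$. Lemma~\ref{lemma:ring} gives a $K_1$-wire $E$ such that $v=Eg$ lies in the closed convex hull of a family of $(K_1,W_{K_1})$-outputs, and
\[
|\ip{\psi\ov v}{bu_2\cdots u_\nu}|\ge\theta^N .
\]
Remove $u_2$ by means of \eqref{difference}. The difference $\Delta_\kappa b$ is harmless, and $\Delta_\kappa u_l$ is again a $(K_l,W_{K_l})$-output. So the remaining $u_l$ can be removed in the same way. With H\"older's inequality this yields
\[
\int_{K_2\times\dots\times K_\nu}\norm{\Delta_{\kappa_2}\cdots\Delta_{\kappa_\nu}(\psi\ov v)}_\cY\,d\kappa\ge c\theta^C .
\]
Next apply the inequality $\norm f_\cY^2\le\int_X\norm{\Delta_hf}_{\cY'}\,dh$ a total of $D$ times. By Lemmas~\ref{lemma:phase}(c) and \ref{lemma:max}(b), the resulting difference of $\psi$ is a bounded multiple of a harmless function. Thus
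\begin{equation}\label{relative}
\int_{L_1\times\dots\times L_k}\norm{\Delta_{\kappa_1}\cdots\Delta_{\kappa_k}v}_\cY\,d\kappa\ge c\theta^C,
\end{equation}
where each $L_i$ is one of $K_2,\dots,K_\nu,X$. None of these is contained in $K_1$.

We now remove the differences from \eqref{relative}. Let $v'$ be any iterated difference of $v$ of order less than $k$, and let $L$ be one of the $L_i$. Then $v'$ lies in the closed convex hull of a family of $(K_1,W_{K_1})$-outputs. Enlarge $\cY$ so that it is closed, convex, and invariant under multiplication by unimodular constants. By a partition of unity, choose $b_\kappa\in\cY$ depending continuously on $\kappa\in L$ so that
\[
\int_L\norm{\Delta_\kappa v'}_\cY\,d\kappa\le2\Big|\int_L\ip{\Delta_\kappa v'}{b_\kappa}\,d\kappa\Big|=2|\ip{v'}{Bv'}| .
\]
Here $B$ is the $L$-wire with kernel $B(x,x+\kappa)=b_\kappa(x)$.

Since $K_1+L$ has larger dimension than $K$, its outputs are harmless by the induction hypothesis. By Lemmas~\ref{lemma:extend} and \ref{lemma:max}(a), $Bv'$ is therefore harmless. Hence
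\[
\int_L\norm{\Delta_\kappa v'}_\cY\,d\kappa\le2\norm{v'}_{\cY'} .
\]
Using this $k$ times in \eqref{relative}, we find a harmless $b'$ with
\[
c\theta^C\le|\ip v{b'}|=|\ip g{E^*b'}| .
\]
The function $E^*b'$ is harmless, and is the desired replacement for $u_1$.
\end{proof}

\medskip\noindent{\bf Construction of switches.}\
For subtori $L_1,\dots,L_k$, define the box norm and the dual function by
\begin{align*}
\norm v_{L_1,\dots,L_k}^{2^k}&=\int\prod_{\omega\in\{0,1\}^k}\cC^{|\omega|}v(x+\omega\cdot h)\,dx\,dh,\\
\cD_{L_1,\dots,L_k}v(x)&=\int\prod_{\omega\ne0}\cC^{|\omega|+1}v(x+\omega\cdot h)\,dh,
\end{align*}
where $h\in L_1\times\dots\times L_k$. Both are symmetric in the $L_l$. Omitting the subscripts on $\cD$, we have $\ip v{\cD v}=\norm v_{L_1,\dots,L_k}^{2^k}$. For the empty list we put $\cD v=1$.

Fix an admissible subtorus $H$ of codimension $q$. Let $\cT(L_1,\dots,L_k)$ be the family of those $f\in\cB(H)$ which satisfy
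\[
|\ip gf|\le\norm g_{L_1,\dots,L_k}\qquad\text{for all }g\in\ball .
\]
By $k$ applications of the Cauchy--Schwarz inequality, a function $f\in\cB(H)$ belongs to this family provided that the following condition holds.
\begin{quote}
$(*)$ For each $x$, the function $f(x+\zeta_1+\dots+\zeta_k)$ of $\zeta\in L_1\times\dots\times L_k$ is an average of products of functions bounded by $1$, each of which is independent of at least one $\zeta_l$.
\end{quote}
The substitution $h_l\mapsto h_l-\zeta_l$ shows that $\cD v$ satisfies $(*)$ whenever $v\in\cB(H)$. In particular,
\begin{equation}\label{dualnorm}
\norm{\cD v}_{L_1,\dots,L_k}\ge\norm{\cD v}_2^2\ge\norm v_{L_1,\dots,L_k}^{2^{k+1}} .
\end{equation}

\begin{lemma}\label{lemma:base}
If $k\geq1$ and no $L_l$ is contained in $H$, then $\cT(L_1,\dots,L_k)$ is harmless.
\end{lemma}

\begin{proof}
We use induction on $k$. The members of $\cT(L_1)$ are invariant under the large subtorus $H+L_1$. So let $k\ge2$.

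Put $K=H+L_1+L_2$, and choose $r$ with $K_r\subset H$. We will show that $\norm g_{\cT(L_1,\dots,L_k)}\le C\norm g_\cO^c$ for a family $\cO$ of $(K,\{1,r\})$-outputs. Lemmas~\ref{lemma:outputs} and \ref{lemma:max}(a) then complete the proof.

We may replace $g$ by its average over cosets of $H$, and suppose that $\norm g_{L_1,\dots,L_k}\ge\theta$. All functions in the rest of the proof are $H$-invariant. We regard them as functions on $X/H$, and we write $L_l$ also for the image of $L_l$ in $X/H$. The element $r$ acts as the identity on $X/H$.

\smallskip
\emph{Step 1: a wire.}
For $f\in\cB(H)$,
\[
\cD f(x)=\int_{L_1}\cD_{L_2,\dots,L_k}(\Delta_af)(x)\,f(x+a)\,da .
\]
By the induction hypothesis, this expresses $\cD f$ as the image of $f$ under an $L_1$-wire. Likewise $\cD f$ is the image of $f$ under an $L_2$-wire. Averaging over $H$ is an $H$-wire. Consequently $v=\cD\cD g$ has the form $Eg$, where $E$ is a $K$-wire whose kernel is $H$-invariant in each variable. By \eqref{dualnorm}, $\norm v_{L_1,\dots,L_k}\ge\theta^C$.

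\smallskip
\emph{Step 2: a subdivided square.}
For $a\in L_1$ and $b\in L_2$ put
\[
R(\xi,a,b)=\cD_{L_3,\dots,L_k}(\Delta_a\Delta_bv)(\xi),
\]
and define
\[
\Omega(\xi,a,b)=\int_{L_1\times L_2}\prod_{i,j\in\{0,1\}}\cC^{i+j}R(\xi+ia+jb,\ a'-ia,\ b'-jb)\,da'\,db' .
\]
We claim that
\begin{equation}\label{square}
\int\Delta_a\Delta_bv(\xi)\,\ov{\Omega(\xi,a,b)}\,d\xi\,da\,db\ge\norm v_{L_1,\dots,L_k}^{2^{k+2}} .
\end{equation}
Indeed, put $\Phi_p(a,b)=v(p-a-b)\ov{R(p-a-b,a,b)}$. Then
\[
\norm v_{L_1,\dots,L_k}^{2^k}=\int\Phi_p(a,b)\,\ov{v(p-a)}\,\ov{v(p-b)}\,v(p)\,dp\,da\,db .
\]
By two applications of the Cauchy--Schwarz inequality, the fourth power of this quantity is at most $\int\prod_{i,j}\cC^{i+j}\Phi_p(a_i,b_j)$. The substitution $a_i=a'-ia$, $b_j=b'-jb$, $p=\xi+a'+b'$ turns this integral into the left side of \eqref{square}.

For $l=1,2$, choose a homomorphism $\sigma_l:X/H\to L_l$ which is the identity on $L_l$. We claim next that for all fixed $\xi,a,b$,
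\begin{align}
x&\mapsto\Omega(\xi+x,\ a,\ b-\sigma_2x)&&\text{belongs to }\cT(L_2,L_3,\dots,L_k),\label{modeone}\\
x&\mapsto\Omega(\xi+x-\sigma_1x,\ a+\sigma_1x,\ b)&&\text{belongs to }\cT(L_1,L_3,\dots,L_k).\label{modetwo}
\end{align}
Both functions are then harmless, by the induction hypothesis.

To prove \eqref{modeone} we verify $(*)$. Replace $x$ by $x+\zeta_2+\zeta'$, where $\zeta'=\zeta_3+\dots+\zeta_k$, and substitute $b'-\zeta_2$ for $b'$. The two factors with $j=1$ become, up to conjugation,
\[
R\big(\xi+ia+b+(1-\sigma_2)(x+\zeta'),\ a'-ia,\ b'-b+\sigma_2(x+\zeta')\big),
\]
and these are independent of $\zeta_2$. The two factors with $j=0$ become
\[
R(\xi+ia+x+\zeta_2+\zeta',\ a'-ia,\ b'-\zeta_2).
\]
If $k=2$ these equal $1$. If $k>2$ they depend on $\zeta'$ only through the first argument, in which $R$ is a dual function for $L_3,\dots,L_k$. So they are averages of products of functions each independent of one of $\zeta_3,\dots,\zeta_k$. This proves \eqref{modeone}.

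The substitution $a'\mapsto a'-a$ shows that $\Omega(\xi+a,-a,b)=\ov{\Omega(\xi,a,b)}$. Thus \eqref{modetwo} is \eqref{modeone} with the roles of $L_1$ and $L_2$ interchanged.

\smallskip
\emph{Step 3: the switch.}
For $x,s,s'$ in a common coset of $K$, put
\[
M(x,s,s')=\int\Omega(\xi,a,b)\,\ov{E(\xi,x)}\,E(\xi+a,s')\,\ov{E(\xi+a+b,s)}\,v(\xi+b)\,d\xi\,da\,db,
\]
where $\xi$ ranges over that coset. Write $s=\pi_0x+z$ and $s'=\pi_0x+z'$, with $z,z'\in K$ and $\pi_0$ a fixed idle map. This exhibits $M$ as a function of $(x,z,z')$; the torus $Y$ is trivial.

Substitute $v=Eg$ at three corners of the square in \eqref{square}. The left side becomes $\ip gu$, where $u$ is the output of $M$ with $\phi=\ov{g(s)}$ and $\phi'=g(s')$. Hence $|\ip gu|\ge\theta^C$.

It remains to show that these switches form a $(K,\{1,r\})$-class. Let $\pi$ be an idle map for $K$. We claim that $M(x,s,s')$ is harmless when its three arguments have any of the labels
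\begin{equation}\label{modes}
(1,\pi,1),\qquad(\pi,1,1),\qquad(\pi,\pi,\pi).
\end{equation}
The last case is (H2).

In the first case, give $\xi,a,b$ the labels $1,0,-\sigma_2$. The factor $\Omega$ is harmless by \eqref{modeone}. The factors $E(\xi,x)$ and $E(\xi+a,s')$ fall under (H1). The other two factors involve only the labels $1-\sigma_2$ and $\pi$, which vanish on the large subtorus $H+L_2$.

In the second case, give $\xi,a,b$ the labels $1-\sigma_1,\sigma_1,0$. The factor $\Omega$ is harmless by \eqref{modetwo}. The factors $E(\xi+a,s')$ and $E(\xi+a+b,s)$ fall under (H1). The other two factors are invariant under $H+L_1$. This proves the claim.

The ring of $M$ is
\[
\Lambda_M(x_0,\dots,x_{N-1})=\int\prod_{i\text{ even}}M(x_i,s_i,s_{i+1})\,\ov{M(x_{i+1},s_{i+2},s_{i+1})}\,ds,
\]
where the $s_i$ range independently over $x_0+K$. On $X/H$, any word for $(K,\{1,r\})$ has the entry $1$ at one even position $i_0$ and at one odd position $i_1$, and has an idle map $\pi$ elsewhere.

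Give the label $1$ to $s_{i_0+1},\dots,s_{i_1}$, taken in cyclic order, and give the label $\pi$ to the other $s_i$. The factors at positions $i_0$ and $i_1$ then have the first type in \eqref{modes}. Those strictly between have the second type, and the rest have the third. So the ring is harmless.
\end{proof}

\begin{proof}[Conclusion of proof of Proposition~\ref{prop:torus}]
We must deduce $(S_q)$. Let $H_1,\dots,H_\nu$ be distinct admissible subtori of codimension at most $q$, and let $f_l\in\cB(H_l)$. It suffices to bound
\[
\theta=|\ip\psi{f_1\cdots f_\nu}| .
\]
Suppose that $H=H_1$ has codimension exactly $q$. Then no other $H_l$ is contained in $H$. Put $g=\psi\,\ov{f_2\cdots f_\nu}$, and let $v$ be the average of $g$ over cosets of $H$. Then
\[
|\ip{\psi\ov v}{f_2\cdots f_\nu}|=\norm v_2^2\ge\theta^2 .
\]
Eliminate each $f_l$, $l\ge2$, by the Cauchy--Schwarz inequality along $H_l$, and then take $D$ further differences along $X$. This gives
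\[
\int\Big|\int_X\Delta_{\kappa_2}\cdots\Delta_{\kappa_\nu}\Delta_{h_1}\cdots\Delta_{h_D}(\psi\ov v)\Big|\,d\kappa\,dh\ge\theta^C .
\]
By Lemma~\ref{lemma:phase}(c), the Fourier coefficients of the difference of $\psi$ which appears here have bounded $\ell^1$ norm. Moreover, every Fourier coefficient of a function $f$ is bounded by $\norm f_{X,X}$. It follows that
\[
\norm v_{L_1,\dots,L_k}\ge c\theta^C,
\]
where the list consists of $H_2,\dots,H_\nu$ and $D+2$ copies of $X$. Hence
\[
\ip g{\cD v}=\ip v{\cD v}\ge c\theta^C .
\]

Thus $f_1$ may be replaced by $\cD v$. This function still belongs to $\cB(H_1)$, and it is harmless by Lemma~\ref{lemma:base}. Make such a replacement for each $H_l$ of codimension $q$ in turn. The remaining $f_l$ are already harmless, so the whole product becomes harmless. Since $\fY$ is negligible, $\theta\le C\lambda^{-c}$.
\end{proof}

\section{Two extensions}

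We use the following result \cite[Theorem 2.2]{christ}: if the $\ell_j$ have rational matrices with respect to some bases, then every nondegenerate polynomial has a finite witness.

\begin{lemma}\label{lemma:algebraic}
If $\{\ell_j\}$ is algebraic, then every nondegenerate polynomial has a finite witness.
\end{lemma}

\begin{proof}
Let $F\subset\reals$ be a number field containing all the entries. The maps $\ell_j:F^d\to F^{d_j}$ are $\rationals$-linear. So the maps $\tilde\ell_j$ which they induce on $(F\otimes_\rationals\reals)^d$ have rational matrices.

The algebra $F\otimes_\rationals\reals$ is a product of fields, and one factor is the copy of $\reals$ given by the inclusion $F\subset\reals$. Accordingly $\tilde\ell_j(y,y')=(\ell_j(y),\ell_j'(y'))$ for certain linear maps $\ell'_j$. If $P$ is nondegenerate, then so is $\tilde P(y,y')=P(y)$, as one sees by setting $y'=0$. Hence $\tilde P$ has a finite witness. The projection of that witness to $\reals^d$ is a witness for $P$.
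\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
Among the polynomials of degree at most $D$, choose a complement to the degenerate ones, and let $\Sigma$ be its unit sphere. Degenerate terms can be absorbed into the $f_j$. So it suffices to prove \eqref{decay} uniformly for $P\in\Sigma$.

By Lemma~\ref{lemma:algebraic} and compactness, there are finitely many balanced families such that each $P\in\Sigma$ satisfies $\sum_\alpha\eps_\alpha P(a_\alpha)\ne0$ for at least one of them. By \eqref{taylor}, for each $(P,y)\in\Sigma\times\reals^d$ the hypothesis of Theorem~\ref{thm:vdc} holds uniformly in a neighborhood of $(P,y)$. The order of the operator is at most $D$, and $m$ is bounded independently of $(P,y)$. A finite covering of $\Sigma\times\operatorname{supp}\eta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Apply \eqref{taylor} to a Taylor polynomial of $P$ at $y$ which has a finite witness. We obtain an operator $L_D$, of order at most the degree of that polynomial, with $L_DP(y)\ne0$. Now use Theorem~\ref{thm:vdc} and a partition of unity. The last assertion follows from Lemma~\ref{lemma:algebraic}.
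\end{proof}

\section{Discussion}

\noindent{\bf Examples.}\
Let $y$ range over the real $k\times k$ matrices, and let $P(y)=\det y$. Take any finite number of maps, each of which restricts $y$ or its transpose to a proper rational subspace of $\reals^k$. The operator $\det(\partial/\partial y_{ab})$ annihilates every polynomial in any one of these maps, while it sends $P$ to $k!$. So $P$ is nondegenerate, and \eqref{decay} holds. The ranks here can be as large as $k^2-k$, and the nullspaces can be far from general position.

Theorem~\ref{thm:algebraic} also applies to the phase $y_3^2$ on $\reals^3$, with any number of linear forms whose coefficient vectors are algebraic points of the light cone. It is shown in \cite{christ} that examples of this type cannot be reduced to lower dimensions by slicing.

\medskip
\noindent{\bf The role of the witness.}\
The witness is used only to produce the finite group $W$. That group meets the phase only in Case 1 of Lemma~\ref{lemma:outputs}. Its action on the functions enters through the relation $f_r\circ r=f_r$, in Lemma~\ref{lemma:base}. The rest of the argument carries this one relation through successive layers of structure. At no stage are the functions in a layer described explicitly.

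\medskip
\noindent{\bf Limitations.}\
The exponent in Theorem~\ref{thm:vdc} depends only on the size of the balanced family and on the order of the operator. However, the argument with a maximal algebra supplies no value for it, and we have no information about the optimal exponent. For maps which are not algebraic, Theorem~\ref{thm:main} reduces the question of power decay to the algebraic question of whether a witness exists. We do not consider here slower rates of decay for phases without a witness.

\begin{thebibliography}{99}

\bibitem{christ}
M.~Christ, \emph{Bounds for multilinear sublevel sets via Szemer\'edi's theorem}, arXiv:1107.2350.

\bibitem{reduction}
M.~Christ, \emph{Multilinear oscillatory integrals via reduction of dimension}, arXiv:1107.2352.

\bibitem{CLTT}
M.~Christ, X.~Li, T.~Tao, and C.~Thiele, \emph{On multilinear oscillatory integrals, nonsingular and singular}, Duke Math. J. 130 (2005), 321--351.

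\bibitem{COS}
M.~Christ and D.~Oliveira e Silva, \emph{On trilinear oscillatory integrals}, Rev. Mat. Iberoam. 30 (2014), 667--684.

\bibitem{DMV}
D.~Dong, D.~Maldague, and D.~Villano, \emph{Special cases of power decay in multilinear oscillatory integrals}, arXiv:1904.05428.

\bibitem{FK}
H.~Furstenberg and Y.~Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math. 34 (1978), 275--291.

\bibitem{gowers}
W.~T.~Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001), 465--588.

\bibitem{greenblatt}
M.~Greenblatt, \emph{Simply nondegenerate multilinear oscillatory integral operators with smooth phase}, Math. Res. Lett. 15 (2008), 653--660.

\bibitem{host}
B.~Host, \emph{Ergodic seminorms for commuting transformations and applications}, Studia Math. 195 (2009), 31--49.

\bibitem{HK}
B.~Host and B.~Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005), 397--488.

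\bibitem{manners}
F.~Manners, \emph{True complexity and iterated Cauchy--Schwarz}, arXiv:2109.05731.

\bibitem{PP}
S.~Peluse and S.~Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024), 865--903.

\bibitem{stein}
E.~M.~Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\end{thebibliography}
\end{document}
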